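\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage,bm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\ftwo}{\mathbb{F}_2}
\newcommand{\eps}{\varepsilon}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\df}{\operatorname{df}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\cB}{\mathcal{B}}
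\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}

\title{Near-Optimality of Linear Sketching on Streams of Linear Length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a streaming algorithm which computes a function of $n$ bits under XOR updates in space $c$ can be replaced by a linear sketch of dimension $c \cdot \polylog c$, even if the algorithm is only correct on streams of length $(3/2+\eps)n$. Hosseini, Lovett and Yaroslavtsev~\cite{HLY19} obtained dimension $O(c)$ from streams of length $\Omega(n^2)$. Our result confirms the prediction of Kannan, Mossel, Sanyal and Yaroslavtsev~\cite{KMSY18} that linear sketches are optimal up to polylogarithmic factors on streams of length $2n$. We also obtain dimension $O(c)$ from streams of length $n \cdot \polylog c$. The proofs apply to promise problems and to approximation as well.
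\end{abstract}

\section{Introduction}

Most known algorithms for data streams with deletions store a few linear measurements of their input. A series of works~\cite{LNW14,AHLW16,KMSY18,HLY19,JLY26} explains this by converting an arbitrary streaming algorithm into a linear sketch. Each conversion feeds the algorithm many updates that eventually cancel, and so applies only to algorithms that are correct on long streams. In this paper we show that for binary updates, an average of slightly more than $3/2$ updates per coordinate is enough, at a polylogarithmic cost in the size of the sketch.

\paragraph{Exact sketching for binary data.}
An \emph{XOR stream} of length $L$ is a sequence $i_1,\ldots,i_L \in [n]$, and it describes the vector $x=e_{i_1}+\cdots+e_{i_L} \in \ftwo^n$. A streaming algorithm with space $c \ge 1$ reads the sequence once, keeps $c$ bits between updates, and has free access to a random string. It computes $f$ \emph{on streams of length $L$} if, for each stream with at most $L$ updates, it outputs $f(x)$ with probability at least $2/3$. We allow $f$ to be a partial function.

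\begin{definition}[\cite{KMSY18}]
The \emph{randomized $\ftwo$-sketch complexity} of $f$ is the least $k$ for which there is a random pair, consisting of a linear map $\mathbf{A}:\ftwo^n \to \ftwo^k$ and a function $\mathbf{h}:\ftwo^k \to \{0,1\}$, with $\Pr[\mathbf{h}(\mathbf{A}x)=f(x)] \ge 2/3$ for every $x$ in the domain of $f$.
\end{definition}

A sketch of dimension $k$ can be maintained in space $k$ on streams of any length. The background to the converse is as follows.
\begin{enumerate}
\item Sketches are optimal when the stream length is triply exponential in $n$~\cite{LNW14,AHLW16,KMSY18}.
\item Space $c$ on streams of length $\Omega(n^2)$ gives a sketch of dimension $O(c)$~\cite{HLY19}.
\item A conjecture of~\cite{KMSY18} on two-player communication would imply that sketches are optimal up to polylogarithmic factors already at length $2n$.
\end{enumerate}
Our main result proves the streaming statement in the third item, with room to spare in the length. The proof does not go through the two-player conjecture.

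\begin{theorem}\label{thm:f2}
There is an absolute constant $C$ such that the following holds for every $\eps>0$. If $f$ can be computed in space $c$ on XOR streams of length $(3/2+\eps)n$, then the randomized $\ftwo$-sketch complexity of $f$ is $O_\eps(c \log^C (2c))$.
\end{theorem}

The bound on the dimension does not depend on $n$. The length is within a factor $3/2+\eps$ of the best possible, since $n$ updates are needed just to describe the all-ones vector. One step of the proof also shows that the polylogarithmic factor can be moved from the dimension to the length.

\begin{theorem}\label{thm:linear}
There is an absolute constant $C$ such that if $f$ can be computed in space $c$ on XOR streams of length $Cn\log^C(2c)$, then the randomized $\ftwo$-sketch complexity of $f$ is $O(c)$.
\end{theorem}

We do not obtain length $O(n)$ and dimension $O(c)$ at the same time; Remark~\ref{rem:barrier} describes an obstacle. We also leave open lengths between $n$ and $3n/2$, and moduli other than two. The exponent $C$ in our proof is large, and the dependence on $\eps$ is exponential in $1/\eps$.

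\paragraph{Extensions to approximation.}
For $f:\ftwo^n \to [0,1]$, say that an algorithm or a sketch with outputs in $[0,1]$ has \emph{squared error} $\eps_0$ if its output $\mathbf{o}$ satisfies $\E|\mathbf{o}-f(x)|^2 \le \eps_0$ on every input.

\begin{theorem}\label{thm:approx}
Let $\eps>0$ and $0<\delta<1$. If a streaming algorithm with space $c$ has squared error $\eps_0$ for $f$ on XOR streams of length $(3/2+\eps)n$, then $f$ has a linear sketch with squared error $\eps_0+\delta$ and dimension $O_\eps\big(c\,(\log(2c)/\delta)^{C}\big)$, where $C$ is an absolute constant.
\end{theorem}

\paragraph{Techniques.}
As in~\cite{HLY19}, we split $x$ into random additive shares and give one share to each player in a one-way protocol. After the messages are fixed, the last player sees $x$ plus a sum of independent random variables of nearly full entropy. If the distribution of this sum is invariant under a subspace, then the output depends only on $x$ modulo that subspace, and we have a sketch. A uniform share costs about $n/2$ updates, so we can afford only two of them besides the last one. The proof has three steps.

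The first step is a mixing theorem: $\polylog c$ shares suffice for approximate invariance under a subspace of codimension $O(c)$. We derive this from the polynomial Freiman--Ruzsa theorem~\cite{GGMT25}. That many shares are affordable if they are supported on a random set $S$ containing a $1/\polylog c$ fraction of the coordinates. We then get invariance under a large subspace of $\ftwo^S$.

This subspace may depend on $S$ in an arbitrary way. The second step removes the dependence by using several overlapping sets $S$. We find fixed linearly independent vectors $v_i$ such that the sum is invariant under $v_i$ for all but a few $i \in S$. So the sparse shares erase a random subset of a fixed collection of directions.

The third step passes from this small random subset to almost all directions. We choose new distributions for the shares so as to maximize the success probability minus a relative entropy penalty. At the maximum, the two dense shares can depend strongly on only a few directions $v_i$, because otherwise it would pay to condition on one of them being erased. They cannot depend weakly on any direction, because their convolution would then split into pieces with a smaller penalty. Hence they are exactly invariant under all but $c \cdot \polylog c$ of the $v_i$.

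\paragraph{Previous work.}
The closest result is that of Hosseini, Lovett and Yaroslavtsev~\cite{HLY19}, whose communication model we use. They obtain invariance from Chang's lemma, with $\Omega(n)$ uniform shares. For integer updates, Kallaugher and Price~\cite{KP20} separate streaming from sketching under restrictions on the length or the intermediate values of the stream, and Jiang, Liu and Yu~\cite{JLY26} give a conversion for streams of polynomial length.

Our mixing theorem is a statement of Bogolyubov type. For a set of density $2^{-d}$ and a bounded number of summands, Sanders~\cite{San12}, building on Croot and Sisask~\cite{CS10}, finds a subspace of codimension $O(d^4)$. This was recently improved to $O(d^3)$ with four summands~\cite{Fei26,HKL26} and to $O(d^2)$ with more~\cite{HKL26,PRS26}. A loss of a power of $d$ is too much for our purposes. We use instead the sums, fibres and endgame of Gowers, Green, Manners and Tao~\cite{GGMT25}, arranged in a tree as in Ar{\i}kan's polarization~\cite{Ari09}. Cohen and Zakharov~\cite{CZ25} earlier iterated these operations to treat sets of moderate doubling, and Lemma~\ref{lem:step} is a quantitative relative of their theorem for dense distributions. The second step borrows from random sampling in matroids~\cite{Kar98} and from sample compression~\cite{LW86}. The splitting in the third step is a weighted form of Dyson's $e$-transform (see~\cite{TV06}), and the use of a penalized extremizer follows~\cite{GGMT25}.

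\section{Sketching from protocols on inputs of small weight}\label{sec:main}

\subsection{Model}

Bold letters denote random variables. We write $\ftwo^S$ for the space of vectors supported on $S \subseteq [n]$, $\bu_V$ for an independent uniform element of a subspace $V$, and $U$ for the uniform distribution on $\ftwo^n$. A \emph{$q$-random} subset contains each element independently with probability $q$. Entropy and $\log$ are in base two, while the relative entropy $\KL$ uses natural logarithms.

\paragraph{Protocols.}
In a \emph{one-way broadcasting protocol}, $M$ players hold $x_1,\ldots,x_M \in \ftwo^n$ and share a random string. They speak in order, and each sees all earlier messages. The first $M-1$ players send $c$ bits each, and the last one announces an element of a finite set $\mathcal{O}$.

A task is given by a \emph{payoff} $u:\ftwo^n \times \mathcal{O} \to [0,1]$. The protocol has \emph{value $\nu$ on weight $L$} if its output $\mathbf{o}$ satisfies $\E\, u(x_1+\cdots+x_M,\mathbf{o}) \ge \nu$ whenever the Hamming weights of $x_1,\ldots,x_M$ sum to at most $L$.

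A streaming algorithm with space $c$ gives such a protocol for every $M$. Each player feeds it one update for each nonzero coordinate of her input, and then passes on its state. The length of the resulting stream is the total weight.

\paragraph{Linear sketches.}
A sketch of dimension $k$ is a distribution over maps $x \mapsto h(Ax)$, with $A:\ftwo^n \to \ftwo^k$ linear and $h:\ftwo^k \to \mathcal{O}$ arbitrary. It has value $\nu$ if its expected payoff is at least $\nu$ on every $x$.

\paragraph{Simulation theorem.}
Theorems~\ref{thm:f2} and~\ref{thm:approx} are deduced in Section~\ref{sec:consequences} from the following.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$, and for each $0<\eps\le 1/2$ a constant $C_\eps$, such that the following holds. Let $c \ge 1$, $0<\delta<1$ and $\Lambda=C_\eps(\log(2c)/\delta)^C$. If a one-way broadcasting protocol with at least $\Lambda$ players and $c$ bits per message has value $\nu$ on weight $(3/2+\eps)n$, then there is a sketch of dimension at most $c\Lambda$ with value $\nu-\delta$.
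\end{theorem}

\subsection{Two tools}

The \emph{deficiency} of a random variable $\x$ in a finite $\ftwo$-vector space $G$ is $\dim G-H(\x)$. The first tool is proved in Section~\ref{sec:mixing}.

\begin{theorem}[Mixing]\label{thm:mixing}
There is an absolute constant $C_0 \ge 1$ with the following property. Let $d \ge 1$ and $0<\eta \le 1/2$, and let $N \ge \log^{C_0}(2d/\eta)$ be a power of two. Let $\x$ be the sum of $N$ independent random variables in $G$ whose average deficiency is at most $d$. Then there is a subspace $R \le G$ of codimension at most $C_0 d$ such that $\x$ and $\x+\bu_R$ have total variation distance at most $\eta$.
\end{theorem}

For a distribution $\mu$ on $\ftwo^n$ and a vector $v \ne 0$, put $\bar\mu(y)=\frac12(\mu(y)+\mu(y+v))$ and
\[
\Delta_v(\mu)=\KL(\mu\|\bar\mu)=\KL(\mu\|U)-\KL(\bar\mu\|U).
\]
This vanishes exactly when $\mu$ is invariant under adding $v$. Call a distribution $\beta$ of full support \emph{$p$-biased along $v$} if, on every pair $\{y,y+v\}$, its two conditional probabilities are $p$ and $1-p$. We write $*$ for convolution of distributions. The second tool is proved in Section~\ref{sec:gap}.

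\begin{lemma}[Gap]\label{lem:gap}
For every $0<p\le 1/2$ there are $\tau \in (0,1]$ and $\Delta_0>0$ such that the following holds. Let $\beta$ be $p$-biased along $v$, and define
\[
\cost(\mu_1,\mu_2,\mu_3)=\KL(\mu_1\|U)+\KL(\mu_2\|U)+\tau\,\KL(\mu_3\|\beta).
\]
If $0<\Delta_v(\mu_1)+\Delta_v(\mu_2) \le \Delta_0$, then there is a random triple of distributions $(\mu_1',\mu_2',\mu_3')$ with
\[
\E[\mu_1'*\mu_2'*\mu_3']=\mu_1*\mu_2*\mu_3
\qquad\text{and}\qquad
\E\cost(\mu_1',\mu_2',\mu_3')<\cost(\mu_1,\mu_2,\mu_3).
\]
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Here and in Section~\ref{sec:directions}, $\tilde O(\cdot)$ hides a factor $O_\eps((\log(2c)/\delta)^{O(1)})$. We construct a sketch of value $\nu-8\delta$, which suffices after rescaling $\delta$. We may assume $\nu \ge 8\delta$, and so $\delta \le 1/8$. By the minimax theorem, it is enough to fix a distribution $\cD$ on $\ftwo^n$ and find a sketch of dimension $\tilde O(c)$ whose average payoff over $\x \sim \cD$ is at least $\nu-8\delta$. Set
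\[
K=\lceil C_0(c+1)\rceil,\qquad t=1024\lceil\ln(K/\delta)\rceil,\qquad \eta=\delta/t.
\]
Let $N$ be the least power of two with $N \ge \log^{C_0}(2(c+1)/\eta)$, and set
\[
\kappa=N(c+1),\qquad q=\frac{\eps}{8tN},\qquad p=\frac{\eps}{4}.
\]
Then $t,N,1/q=\tilde O(1)$, $K,\kappa=\tilde O(c)$ and $2^{-N}\le\eta$.

\paragraph{The inputs.}
Let $\bP$ be a $q$-random subset of $[n]$. Independently for $g=1,\ldots,t$, let $\bS_g$ be the union of $\bP$ and a $q$-random subset of $[n]\setminus\bP$. We use the last $tN+4$ players, and give zero to any earlier ones. In order of speaking, they receive the following inputs, where those in items 1--3 are independent given the sets.
\begin{enumerate}
\item There are $t$ \emph{groups} of $N$ players. Each player in group $g$ receives a uniform element of $\ftwo^{\bS_g}$. Let $\z$ be the sum of all these inputs.
\item Two players receive uniform $\y_1,\y_2\in\ftwo^n$.
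\item One player receives $\y_3\sim\beta$. Under $\beta$ the coordinates are independent, uniform on $\bP$, and equal to one with probability $p$ outside $\bP$.
\item The last player receives $\x+\z+\y_1+\y_2+\y_3$, for an independent $\x\sim\cD$.
\end{enumerate}
For each value of $\x$, the expected total weight is at most $(3/2+tNq+q/2+p)n\le(3/2+\eps/2)n$. The coordinates contribute independently, each at most $tN+4$. By Chebyshev's inequality, the weight exceeds $(3/2+\eps)n$ with probability at most $4(tN+4)^2/(\eps^2n)$. We may assume that this is at most $\delta$, as otherwise $n=\tilde O(1)$ and the sketch can store all of $x$. We can therefore fix the shared randomness so that the average payoff is at least $\nu-\delta$.

\paragraph{Invariance inside each group.}
Let $\m$ be the transcript of the $t$ groups, and fix a value $m$. Let $A_{g,j}\subseteq\ftwo^n$ be the set of inputs on which player $j$ of group $g$ sends her message in $m$, given the earlier messages in $m$. For $S,T\subseteq[n]$ define
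\[
w_g(S)=\prod_{j=1}^N \frac{|A_{g,j}\cap\ftwo^S|}{2^{|S|}},
\qquad
W_g(T)=\E\, w_g(T\cup \mathbf{T}'),
\]
where $\mathbf{T}'$ is a $q$-random subset of $[n]\setminus T$. Given the earlier messages, group $g$ produces its part of $m$ with probability $w_g(S)$ when $\bS_g=S$, and with probability $W_g(P)$ when $\bP=P$. This part has at most $2^{Nc}$ possible values. So, with $m=\m$ random,
\begin{equation}\label{eq:typical}
\Pr[w_g(\bS_g)<2^{-\kappa}]\le\eta,\qquad \Pr[W_g(\bP)<2^{-\kappa}]\le\eta.
\end{equation}

Given $m$ and all the sets, the inputs of the groups are independent. If $\bS_g=S$, those of group $g$ are uniform on the sets $A_{g,j}\cap\ftwo^S$, and their deficiencies in $\ftwo^S$ sum to $\log(1/w_g(S))$. When $w_g(S)\ge2^{-\kappa}$, let $R_g(S)\le\ftwo^S$ be the subspace given by Theorem~\ref{thm:mixing} with $d=c+1$. Otherwise let $R_g(S)=\ftwo^S$. In both cases $R_g(S)$ depends only on $m$, $g$ and $S$, and has codimension at most $K$ in $\ftwo^S$. Put
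\[
\cR=R_1(\bS_1)+\cdots+R_t(\bS_t),\qquad \tilde\z=\z+\bu_{\cR}.
\]
By~\eqref{eq:typical} and Theorem~\ref{thm:mixing}, the conditional distributions of $\z$ and $\tilde\z$ given $\m$ and the sets are at expected distance at most $2t\eta=2\delta$. From now on the last player's input uses $\tilde\z$ in place of $\z$. The average payoff is still at least $\nu-3\delta$.

\paragraph{Fixed directions.}
The next lemma is proved in Section~\ref{sec:directions}. Its point is that the vectors $v_i$ are chosen without knowing the sets $\bS_g$.

\begin{lemma}\label{lem:directions}
There is $K'=\tilde O(c)$ such that, with probability at least $1-2\delta$, the value $(P,m)$ of $(\bP,\m)$ has the following properties. First, $W_g(P)\ge2^{-\kappa}$ for all $g$. Second, there are a subspace $Q\le\ftwo^P$ of codimension at most $2K$ in $\ftwo^P$, vectors $v_i\in e_i+\ftwo^P$ for $i\notin P$, and an index $g_0$, such that given $(P,m)$ the event
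\begin{equation}\label{eq:good}
Q\subseteq\cR,\quad\text{and}\quad v_i\in\cR\ \text{ for all but at most $K'$ elements } i\in\bS_{g_0}\setminus P
\end{equation}
has probability at least $1-2\delta$.
\end{lemma}

Fix such a pair $(P,m)$ whose conditional payoff is at least $\nu-5\delta$. Let $\sigma_0$ be the distribution of $\omega=(\bS_1,\ldots,\bS_t)$ given $(P,m)$ and~\eqref{eq:good}. With $\omega\sim\sigma_0$ the payoff is at least $\nu-7\delta$. Note that $\beta$ is $p$-biased along every $v_i$, because it is uniform on $P$ and $v_i$ changes only coordinate $i$ outside $P$.

\paragraph{An extremal choice of the inputs.}
Take $\tau$, $\Delta_0$ and $\cost$ from Lemma~\ref{lem:gap}, and set
\[
\lambda=\frac{\delta}{3c},\qquad \tau'=\frac{\Delta_0}{\ln(8/q)}.
\]
Let $\pi$ be a transcript of the three players who hold $\y_1,\y_2,\y_3$. Let $h:\ftwo^n\to\mathcal{O}$ be the last player's output function after seeing $(m,\pi)$, and put
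\[
\phi_\omega(y)=\E\big[u(\x,h(\x+\tilde\z+y))\ \big|\ P,m,\omega\big].
\]
The function $\phi_\omega$ is invariant under the subspace $\cR$ determined by $\omega$. For distributions $\mu_1,\mu_2,\mu_3$ on $\ftwo^n$ and $\sigma$ on the support of $\sigma_0$, define
\[
\Phi(\mu_1,\mu_2,\mu_3,\sigma)=\E_{\omega\sim\sigma}\ \E_{\y\sim\mu_1*\mu_2*\mu_3}\phi_\omega(\y)-\lambda\cost(\mu_1,\mu_2,\mu_3)-\lambda\tau'\,\KL(\sigma\|\sigma_0).
\]
Given $\pi$, the variables $\y_1,\y_2,\y_3$ are independent of each other and of $(\omega,\tilde\z,\x)$. Their conditional distributions have cost at most $\ln(1/\Pr[\pi])$, which is at most $3c$ on average over $\pi$. So we can fix $\pi$ such that $\Phi$ takes a value of at least $\nu-8\delta\ge0$. Let $(\mu_1,\mu_2,\mu_3,\sigma)$ maximize $\Phi$; a maximizer exists by compactness. Since $\Phi\ge0$ there,
\begin{equation}\label{eq:sigma}
\KL(\sigma\|\sigma_0)\le 1/(\lambda\tau')=\tilde O(c).
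\end{equation}

Every $\phi_\omega$ is $Q$-invariant. Hence $\mu_1$ is $Q$-invariant too, as otherwise averaging it over $Q$ would lower the cost and leave the first term of $\Phi$ unchanged. Let
\[
J=\{i\notin P:\ \Delta_{v_i}(\mu_1)+\Delta_{v_i}(\mu_2)>0\}.
\]

\begin{claim}\label{claim:J}
$|J|=\tilde O(c)$.
\end{claim}

\begin{proof}
Let $i\in J$. The first term of $\Phi$ is linear in $\mu_1*\mu_2*\mu_3$, so Lemma~\ref{lem:gap} and maximality give $\Delta_{v_i}(\mu_1)+\Delta_{v_i}(\mu_2)>\Delta_0$.

Maximality in $\sigma$ means that $\sigma(\omega)$ is proportional to $\sigma_0(\omega)\exp(\E\phi_\omega(\y)/(\lambda\tau'))$. Replacing $\sigma$ by another distribution $\sigma'$ therefore lowers $\Phi$ by exactly $\lambda\tau'\KL(\sigma'\|\sigma)$. Let $\theta_i=\Pr_\sigma[v_i\in\cR]$. If $\theta_i>0$, condition $\sigma$ on the event $v_i\in\cR$, which lowers $\Phi$ by $\lambda\tau'\ln(1/\theta_i)$. All remaining $\phi_\omega$ are $v_i$-invariant, so averaging $\mu_1$ and $\mu_2$ along $v_i$ now raises $\Phi$ by more than $\lambda\Delta_0$. Thus $\tau'\ln(1/\theta_i)\ge\Delta_0$. In all cases $\theta_i\le q/8$, and~\eqref{eq:good} gives
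\[
\E_\sigma|\bS_{g_0}\cap J|\le K'+q|J|/8.
\]

Under $\sigma_0$, the set $\bS_{g_0}\setminus P$ has density at most $2^{\kappa+1}$ with respect to a $q$-random subset of $[n]\setminus P$. So by~\eqref{eq:sigma}, under $\sigma$ it has relative entropy $D\le1/(\lambda\tau')+\kappa+1$ with respect to such a subset. The variational formula for relative entropy gives
\[
-\E_\sigma|\bS_{g_0}\cap J|\le D+|J|\ln(1-q+q/e)\le D-q|J|/2.
\]
The two inequalities yield $3q|J|/8\le K'+D$.
\end{proof}

The distribution $\mu_1$ is invariant under $E=Q+\operatorname{span}\{v_i: i\notin P\cup J\}$, which has codimension at most $2K+|J|=\tilde O(c)$ in $\ftwo^n$. On input $x$, sample $\omega\sim\sigma$, sample $\tilde\z$ given $(P,m,\omega)$, sample $\y\sim\mu_1*\mu_2*\mu_3$, and output $h(x+\tilde\z+\y)$. The distribution of the output depends only on $x+E$, so we may replace $x$ by a fixed representative of this coset. This is a sketch of dimension $\tilde O(c)$. Its average payoff is the first term of $\Phi$, which is at least $\nu-8\delta$. \qed

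\section{Mixing with polylogarithmically many summands}\label{sec:mixing}

\subsection{Entropy}

For random variables $\ba,\bb$ in a finite $\ftwo$-vector space $G$, let $d[\ba;\bb]=H(\ba'+\bb')-\frac12H(\ba)-\frac12H(\bb)$, where $\ba',\bb'$ are independent copies. We use two results from~\cite{GGMT25}: the entropic polynomial Freiman--Ruzsa theorem (Theorem 1.8 there) and the entropic Balog--Szemer\'edi--Gowers lemma (Appendix A there).

\begin{theorem}[\cite{GGMT25}]\label{thm:pfr}
For every $\ba$ there is a subspace $V\le G$ with $d[\ba;\bu_V]\le6\,d[\ba;\ba]$.
\end{theorem}

\begin{lemma}[\cite{GGMT25}]\label{lem:bsg}
For jointly distributed $\ba,\bb$ with sum $\bs$,
\[
\E_{s\sim\bs} d\big[(\ba\mid\bs=s);(\bb\mid\bs=s)\big]\le3I(\ba;\bb)+2H(\bs)-H(\ba)-H(\bb).
\]
\end{lemma}

A \emph{source} on $G$ is a pair $X=(\x;\z)$, where $\x\in G$ and $\z$ is finitely valued side information. Its deficiency is $\df(X)=\dim G-H(\x\mid\z)$. For a space $\Gamma$ of linear forms on $G$, let $\Gamma\x$ list their values at $\x$, and put
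\[
\df_\Gamma(X)=\dim\Gamma-H(\Gamma\x\mid\z).
\]
As a function of $\Gamma$ this is nondecreasing and supermodular, and it lies between $0$ and $\min(\dim\Gamma,\df(X))$. Call $X$ \emph{$\rho$-spread} if $\df_\Gamma(X)\le\rho\dim\Gamma$ for all $\Gamma$.

From independent copies $(\x_j;\z_j)$ of $X$ form the sources
\[
X^+=(\x_1+\x_2;\ \z_1,\z_2),\qquad X^-=(\x_1;\ \z_1,\z_2,\x_1+\x_2).
\]
We have $\df(X^+)\le\df(X)$, and the chain rule gives $\df(X^+)+\df(X^-)=2\df(X)$. We abbreviate $\df_2(X)=\df(X^+)$.

For a subspace $V=\Gamma_0^\perp$, fix a linear projection $\Pi:G\to V$, and let $X_V=(\Pi\x;\ \z,\Gamma_0\x)$. This is a source on $V$. Spaces of forms on $V$ correspond to spaces $\Gamma\supseteq\Gamma_0$, and by the chain rule
\begin{equation}\label{eq:pin}
\df_{\Gamma/\Gamma_0}(X_V)=\df_\Gamma(X)-\df_{\Gamma_0}(X).
\end{equation}

\subsection{Proof of Theorem~\ref{thm:mixing}}

Passing from $X$ to a random one of $X^+,X^-$ preserves the expectation of $\df$. The next lemma says that for spread sources it increases the expectation of $\df_2$ by a constant factor, up to a small error. Since $\df_2\le\df$, the initial value of $\df_2$ must be small.

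\begin{lemma}\label{lem:growth}
If $X^-$ is $\rho$-spread, then
\[
\df_2(X^+)+\df_2(X^-)\ge2\df_2(X)+\tfrac1{72}\big(\df_2(X)-4\rho\df(X)\big).
\]
\end{lemma}

\begin{proof}
Take four independent copies of $X$, and let $\z=(\z_1,\ldots,\z_4)$ and
\[
\ba=\x_1+\x_2,\qquad\bb=\x_1+\x_3,\qquad\bs=\x_1+\x_2+\x_3+\x_4.
\]
By symmetry, $\ba$, $\bb$ and $\ba+\bb$ have the same conditional entropy given $(\bs,\z)$, and any two of them have the same conditional mutual information. Call the latter $I$.

Conditioning on $(\ba+\bb,\bs,\z)$ is the same as conditioning on the two independent tuples $(\z_1,\z_4,\x_1+\x_4)$ and $(\z_2,\z_3,\x_2+\x_3)$. Under this conditioning $\ba$ becomes $\bt=\bt_1+\bt_2$, where $\bt_1$ and $\bt_2$ are the conditioned versions of $\x_1$ and $\x_2$. They are independent, and each is a copy of $X^-$ with its side information fixed. Expectations below are over the two tuples. We have
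\[
\df_2(X^-)=\E\df(\bt)=\dim G-H(\ba\mid\bs,\z)+I,\qquad \df_2(X^+)=\dim G-H(\bs\mid\z).
\]
Since $H(\ba,\bs\mid\z)=2H(\ba\mid\z)$, it follows that
\begin{equation}\label{eq:defect}
\df_2(X^+)+\df_2(X^-)=2\df_2(X)+I.
\end{equation}

Apply Lemma~\ref{lem:bsg} to $\ba,\bb$ for each value of $(\bs,\z)$. Once $\ba+\bb$ is fixed, $\bb$ is a translate of $\ba$, so we get $\E\, d[\bt;\bt]\le3I$. Theorem~\ref{thm:pfr} gives subspaces $V$, depending on the tuples, with $\E\, d[\bt;\bu_V]\le18I$. Fix the tuples and write
\[
\Gamma=V^\perp,\qquad h=H(\Gamma\bt),\qquad h'=H(\bt+\bu_V)-H(\bt)\ge0.
\]
Then $h+h'=2d[\bt;\bu_V]$ and $\df(\bt)=\dim\Gamma-h+h'$. By independence, $H(\Gamma\bt_j)\le h$ for $j=1,2$.

Let $\Gamma_1$ maximize $F(\Gamma')=\df_{\Gamma'}(\bt_1)-\frac12\dim\Gamma'$, chosen as a function of the first tuple only. As $F(\Gamma_1)\ge0$, we have $\dim\Gamma_1\le2\df(\bt_1)$. By supermodularity and maximality,
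\[
\tfrac12\dim(\Gamma\cap\Gamma_1)\ge F(\Gamma\cap\Gamma_1)\ge F(\Gamma)+F(\Gamma_1)-F(\Gamma+\Gamma_1)\ge F(\Gamma)\ge\tfrac12\dim\Gamma-h.
\]
Also $\df_{\Gamma_1}(\bt_2)\ge\df_{\Gamma\cap\Gamma_1}(\bt_2)\ge\dim(\Gamma\cap\Gamma_1)-h$. Hence $\dim\Gamma\le\df_{\Gamma_1}(\bt_2)+3h$, and
\[
\df(\bt)\le\df_{\Gamma_1}(\bt_2)+4d[\bt;\bu_V].
\]
Since $\Gamma_1$ is independent of the second tuple and $X^-$ is $\rho$-spread,
\[
\E\df_{\Gamma_1}(\bt_2)\le\rho\E\dim\Gamma_1\le2\rho\df(X^-)\le4\rho\df(X).
\]
Conditioning does not decrease the expected deficiency, so $\df_2(X)\le\E\df(\bt)\le4\rho\df(X)+72I$. Together with~\eqref{eq:defect}, this proves the lemma.
\end{proof}

\begin{lemma}\label{lem:step}
Let $\alpha=\log(145/144)$. For every source $X$ and every $r=2^j$, there is a subspace $V$ of codimension at most $r^2\df(X)$ with $\df_2(X_V)\le5r^{-\alpha}\df(X)$.
\end{lemma}

\begin{proof}
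From $r$ independent copies of $X$ form
\[
X^{(r)}=(\x_1;\ \z_1,\ldots,\z_r,\ \x_1+\x_2,\ldots,\x_1+\x_r).
\]
The $r-1$ sums have entropy at most $(r-1)\dim G$, so $\df(X^{(r)})\le r\df(X)$. Let $\Gamma_0$ maximize $\df_\Gamma(X^{(r)})-\frac1r\dim\Gamma$, and put $V=\Gamma_0^\perp$ and $Y=X_V$. Then $\dim\Gamma_0\le r^2\df(X)$. By~\eqref{eq:pin} and maximality, $(X^{(r)})_V$ is $\frac1r$-spread. So is $Y^{(r)}$, since these two sources have equivalent side information.

Next we claim that every source obtained from $Y$ by $l\le j$ operations $+$ or $-$ is $\frac1r$-spread. Let $\bu$ be uniform on $V$. An \emph{observation} through a source $Z=(\y;\z)$ on $V$ is the pair $(\bu+\y,\z)$, where the source is independent of $\bu$. It satisfies
\[
\df_\Gamma(Z)=I(\Gamma\bu;\ \bu+\y,\z).
\]
An observation through $Z^+$ can be generated from one through $Z$, by adding a fresh sample of $Z$. An observation through $Z^-$ can be generated from two observations of $\bu$ through independent copies of $Z$. So after $l\le j$ operations, an observation can be generated from $r$ observations through independent copies of $Y$. These are equivalent to one observation through $Y^{(r)}$, and the claim follows by data processing.

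Let $a_l$ be the average of $\df_2$ over the $2^l$ sources obtained by $l$ operations. Their average deficiency is $\df(Y)$. By Lemma~\ref{lem:growth}, for $l<j$,
\[
a_{l+1}-\tfrac4r\df(Y)\ge\tfrac{145}{144}\big(a_l-\tfrac4r\df(Y)\big).
\]
As $a_j\le\df(Y)$, we get $a_0\le(4/r+r^{-\alpha})\df(Y)$. Finally, $\df(Y)\le\df(X)$ by~\eqref{eq:pin}.
\end{proof}

To prove Theorem~\ref{thm:mixing}, we add the summands in pairs, in $\log N$ rounds. Let $L_0=1$ and $L_{l+1}=2L_l^{1+\alpha/3}$. After $l$ rounds we have a subspace $V_l$ and $N/2^l$ independent sources on $V_l$, with average deficiency at most $d/L_l$. At the start $V_0=G$, and the sources are the summands with no side information.

For the next round, let $X$ be a uniformly chosen one of the current sources, with its index added to the side information. Apply Lemma~\ref{lem:step} with the least power of two $r\ge20^{1/\alpha}L_l^{1/3}$. This gives $V_{l+1}\le V_l$ with
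\[
\dim(V_l/V_{l+1})=O(dL_l^{-1/3}),\qquad \df_2(X_{V_{l+1}})\le \frac{d}{2L_{l+1}}.
\]
Replace each source $Z$ by $Z_{V_{l+1}}$, using the same projection for all. The quantity $\df_2(X_{V_{l+1}})$ is the average deficiency of the sum of two sources whose indices are chosen independently. The indices differ with probability at least $1/2$, so the average over distinct pairs is at most $d/L_{l+1}$. Hence some perfect matching of the sources has at most this average. Add the matched sources, keeping all their side information. This completes the round.

Let $R$ be the final subspace. Its codimension is $O(d)$, because $L_l\ge2^l$. Also $\log L_l\ge(1+\alpha/3)^{l-1}$ for $l\ge1$, so the final source has deficiency at most $\eta^2$ if $C_0$ is large enough. This source is a projection of the total sum $\x$ to $R$, and its side information determines $\x+R$. Therefore
\[
H(\x+\bu_R)-H(\x)=\dim R-H(\x\mid\x+R)\le\eta^2.
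\]
The left side is the relative entropy, in bits, of $\x$ with respect to $\x+\bu_R$. Pinsker's inequality finishes the proof. \qed

\section{Fixed directions from random subspaces}\label{sec:directions}

In this section we prove Lemma~\ref{lem:directions}, in the notation of Section~\ref{sec:proof}.

\subsection{Setup}

Fix $m$. For a set $T$ with all $W_g(T)>0$, let $\cL_g(T)$ be the following distribution on pairs $(S,R)$. The set $S$ is the union of $T$ and a $q$-random subset of its complement, reweighted by $w_g(S)/W_g(T)$, and $R=R_g(S)$. Let $\cL(T)=\frac1t\sum_g\cL_g(T)$. In every sample, $R\cap\ftwo^T$ has codimension at most $K$ in $\ftwo^T$. Writing $P+i$ for $P\cup\{i\}$, we have directly from the definitions:
\begin{enumerate}
\item[(i)] $\Pr[\bP=T,\m=m]=q^{|T|}(1-q)^{n-|T|}\prod_gW_g(T)$.
\item[(ii)] Given $(P,m)$, the pairs $(\bS_g,R_g(\bS_g))$ are independent, with distributions $\cL_g(P)$.
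\item[(iii)] For $i\notin P$, the event $i\in S$ has probability $qW_g(P+i)/W_g(P)$ under $\cL_g(P)$, and conditioning on it gives $\cL_g(P+i)$.
\end{enumerate}
Call $i\notin P$ \emph{regular} if $W_g(P+i)\ge(1-1/t)W_g(P)$ for all $g$. By (iii), for regular $i$ and any event $\mathcal{E}$,
\begin{equation}\label{eq:transfer}
\Pr_{\cL(P)}[i\in S\text{ and }\mathcal{E}]\le\Pr_{\cL(P+i)}[\mathcal{E}].
\end{equation}
Set
\[
L=\lceil\log(2K)\rceil+1,\qquad\gamma=\frac1{2L},\qquad\zeta=\frac{q\gamma^2}{32},\qquad\ell=\Big\lceil\frac{\ln(4K)}{\zeta}\Big\rceil.
\]
The quantities $L$, $1/\gamma$, $1/\zeta$ and $\ell$ are all $\tilde O(1)$.

\subsection{Proof of Lemma~\ref{lem:directions}}

We will take $v_i$ in the intersection of $\ell$ subspaces sampled from $\cL(P+i)$. Two things are needed for this to work for most $i$. Such an intersection should contain a vector in $e_i+\ftwo^P$, and this vector should be unique modulo a subspace $Q$ that the actual groups generate.

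\paragraph{Common vectors.}
For $i\in T$, let $f_m(T,i)$ be the probability that $\ell+1$ independent subspaces from $\cL(T)$ have no common vector in $\ftwo^T$ whose $i$-th coordinate is one. Their intersection with $\ftwo^T$ has codimension at most $(\ell+1)K$ in $\ftwo^T$, so it vanishes identically on at most that many coordinates of $T$. Thus $\sum_{i\in T}f_m(T,i)\le(\ell+1)K$.

For regular $i$, (i) and $(1-1/t)^t\ge1/4$ give $\Pr[\bP=P,\m=m]\le\frac4q\Pr[\bP=P+i,\m=m]$. Substituting $T=P+i$, we get
\[
\E_{\bP,\m}\ \sum_{i\text{ regular}}f_{\m}(\bP+i,i)\le\frac{4(\ell+1)K}{q}.
\]
By Markov's inequality and~\eqref{eq:typical}, with probability at least $1-2\delta$,
\begin{equation}\label{eq:Pm}
\sum_{i\text{ regular}}f_m(P+i,i)\le\frac{4(\ell+1)K}{q\delta},\qquad W_g(P)\ge2^{-\kappa}\ \text{ for all }g.
\end{equation}
Fix $(P,m)$ satisfying~\eqref{eq:Pm}. Under $\cL_g(P)$, the set $S\setminus P$ has density at most $2^\kappa$ with respect to a $q$-random set, and so relative entropy at most $\kappa$. This relative entropy is at least the sum of those of the coordinates. A coordinate that appears with probability less than $(1-1/t)q$ contributes at least $q/(2t^2)$. Summing over $g$, at most $2t^3\kappa/q$ coordinates outside $P$ are not regular.

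\paragraph{The subspace $Q$.}
Let $Q$ maximize $\E_{\cL(P)}\dim(R\cap B)-\frac1{16}\dim B$ over subspaces $B\le\ftwo^P$. Let $\cC=\ftwo^P/Q$, and write $\bar R$ for the image of $R\cap\ftwo^P$ in $\cC$. Comparing $Q$ with smaller and with larger subspaces gives
\begin{align}
\E_{\cL(P)}\dim\big((A+(R\cap Q))/A\big)&\ge\tfrac1{16}\dim(Q/A)&&\text{for all }A\le Q,\label{eq:inside}\\
\E_{\cL(P)}\dim(\bar R\cap B)&\le\tfrac1{16}\dim B&&\text{for all }B\le\cC.\label{eq:outside}
\end{align}
Since $\dim\bar R\ge\dim\cC-K$, taking $B=\cC$ shows that $\dim\cC\le2K$.

\begin{claim}\label{claim:Q}
Given $(P,m)$, we have $Q\subseteq\cR$ with probability at least $1-\delta$.
\end{claim}

\begin{proof}
Expose the groups one at a time, and let $A$ be the sum of the spaces $R_g(\bS_g)\cap Q$ exposed so far. After any first group, $\dim(Q/A)\le K$. The left side of~\eqref{eq:inside} is an average of $t$ terms, one for each $\cL_g(P)$, and each term is at most $\dim(Q/A)$. So while at most $t/32$ groups are exposed, some unexposed group has a term of at least $\frac1{32}\dim(Q/A)$. Expose that group next. By (ii), after $t/32$ such steps $\E\dim(Q/A)\le K(31/32)^{t/32}\le\delta$.
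\end{proof}

\paragraph{Uniqueness modulo $Q$.}
Call a regular $i$ \emph{tame} if
\[
\E_{\cL(P+i)}\dim(\bar R\cap B)\le(1-\zeta)\dim B\qquad\text{for all }B\le\cC.
\]
This says that a weak form of~\eqref{eq:outside} survives conditioning on $i\in S$.

\begin{claim}\label{claim:tame}
All but $\tilde O(c)$ regular coordinates are tame.
\end{claim}

\begin{proof}
Choose an integer $n_0=\tilde O(c)$ with $2^\kappa(n_0+1)^{2K}e^{-q\gamma n_0/8}\le1/4$. Suppose that $\cB_0$ is a set of $n_0$ regular coordinates that are not tame. For $i\in\cB_0$, let $B_i\le\cC$ violate the definition, and let $b_i=\dim B_i\ge1$. Say that a sample $(S,R)$ \emph{covers} $i$ if $\bar R\cap B_i$ has codimension at most $\gamma b_i/4$ in $B_i$. By~\eqref{eq:transfer} and Markov's inequality,
\begin{equation}\label{eq:cover}
\Pr_{\cL(P)}[i\in S\text{ and $i$ is not covered}]\le4\zeta/\gamma=q\gamma/8.
\end{equation}

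For $l=0,\ldots,L$ we construct a subspace $\cC_l\le\cC$ and a set $\cB_l\subseteq\cB_0$ with
\[
\dim\cC_l\le2K\cdot2^{-l},\qquad|\cB_l|\ge(1-l\gamma)n_0,\qquad\dim(B_i\cap\cC_l)\ge(1-l\gamma)b_i\ \text{ for }i\in\cB_l.
\]
At $l=L$ this is a contradiction, since $\cC_L=0$ and $L\gamma=1/2$. Start with $\cC_0=\cC$. Given $\cC_l$ and $\cB_l$, let $B_i'=B_i\cap\cC_l$. For $Z\subseteq\cB_l$ with $|Z|\le2K$, put
\[
A_Z=\sum_{i\in Z}B_i',\qquad F_Z=\big\{i\in\cB_l:\ \dim\big((A_Z+B_i')/A_Z\big)>\gamma b_i\big\}.
\]
For a sample from $\cL(P)$, each of the following fails with probability at most $1/4$.
\begin{enumerate}
\item[(a)] $\dim(\bar R\cap\cC_l)\le\frac14\dim\cC_l$.
\item[(b)] Fewer than $q\gamma n_0/2$ elements of $S\cap\cB_0$ are not covered.
\item[(c)] $|S\cap F_Z|\ge q\gamma n_0/2$ for every $Z$ with $|F_Z|\ge\gamma n_0$.
\end{enumerate}
For (a) and (b), use Markov's inequality with~\eqref{eq:outside} and~\eqref{eq:cover}. For (c), use the Chernoff bound for a $q$-random set, the density bound $2^\kappa$, and a union bound over $Z$. Fix a sample that satisfies all three.

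Start with $Z=\emptyset$, and while $F_Z$ contains a covered element, add one such element to $Z$. Adding $i$ raises $\dim A_Z$ by more than $\gamma b_i$, and so by at least one. Hence $|Z|\le2K$ and $\gamma\sum_{i\in Z}b_i\le\dim\cC_l$ throughout. At the end no element of $F_Z$ is covered, so (b) and (c) give $|F_Z|<\gamma n_0$. For $i\in Z$, the space $\bar R\cap B_i'$ has codimension at most $\gamma b_i/4$ in $B_i'$. With (a), this gives
\[
\dim A_Z\le\dim(\bar R\cap\cC_l)+\frac\gamma4\sum_{i\in Z}b_i\le\frac12\dim\cC_l.
\]
Take $\cC_{l+1}=A_Z$ and $\cB_{l+1}=\cB_l\setminus F_Z$. For $i\in\cB_{l+1}$ we have $\dim(B_i'\cap A_Z)\ge\dim B_i'-\gamma b_i$, as required.
\end{proof}

\paragraph{Choosing the directions.}
Let $i$ be tame, and draw $R^{(1)},\ldots,R^{(\ell)}$ independently from $\cL(P+i)$. The intersection of the spaces $\bar R^{(j)}$ has expected dimension at most $2K(1-\zeta)^\ell\le1/2$, so it is zero with probability at least $1/2$. We can therefore fix the $\ell$ samples so that their intersection $R^*$ has two properties:
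\[
R^*\cap\ftwo^P\subseteq Q,\qquad \Pr_{\cL(P+i)}\big[R\cap R^*\cap(e_i+\ftwo^P)=\emptyset\big]\le2f_m(P+i,i).
\]
Choose $v_i\in R^*\cap(e_i+\ftwo^P)$. If this set is empty, or if $i$ is not tame, put $v_i=e_i$.

Suppose $i$ is tame and $v\in R\cap R^*\cap(e_i+\ftwo^P)$. Then $v+v_i\in R^*\cap\ftwo^P\subseteq Q$, so $v_i\in R+Q$. Thus by~\eqref{eq:transfer},
\[
\Pr_{\cL(P)}[i\in S\text{ and }v_i\notin R+Q]\le2f_m(P+i,i).
\]
Sum this over tame $i$ using~\eqref{eq:Pm}, and add the $\tilde O(c)$ coordinates that are not regular or not tame. We obtain
\[
\E_{\cL(P)}\big|\{i\in S\setminus P:\ v_i\notin R+Q\}\big|=\tilde O(c).
\]
The same bound holds under $\cL_{g_0}(P)$ for some $g_0$. Let $K'$ be this bound divided by $\delta$. Markov's inequality and Claim~\ref{claim:Q} show that~\eqref{eq:good} has probability at least $1-2\delta$. \qed

\section{Removing a weak dependence on one direction}\label{sec:gap}

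We first show that a convolution of two distributions can be made $v$-invariant on most of its mass, while its cost barely increases. The third distribution then supplies a strict decrease.

\subsection{Splitting a convolution}

\begin{lemma}\label{lem:split}
For every $0<\theta<1$ there is $C_\theta\ge1$ such that the following holds. Suppose that $\Delta=\Delta_v(\mu_1)+\Delta_v(\mu_2)$ satisfies $0<\Delta\le1/C_\theta$. Then there is a random pair of distributions $(\mu_1',\mu_2')$ such that:
\begin{enumerate}
\item $\E[\mu_1'*\mu_2']=\mu_1*\mu_2$;
\item both are $v$-invariant, except with probability at most $C_\theta\Delta$;
\item $\E\sum_j\KL(\mu_j'\|U)\le\sum_j\KL(\mu_j\|U)+\theta\Delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\mu_j=\bar\mu_j(1+b_j)$, where $|b_j|\le1$ and $b_j(y+v)=-b_j(y)$. Expectations of functions with index $j$ are taken under $\bar\mu_j$. Let
\[
\xi(x)=\tfrac12\big((1+x)\ln(1+x)+(1-x)\ln(1-x)\big).
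\]
Then $\Delta_v(\mu_j)=\E\xi(b_j)$, and $x^2/2\le\xi(x)\le x^2/2+x^4$ on $[-1,1]$. In particular $\E b_1^2+\E b_2^2\le2\Delta$.

Let $L=\lceil25/\theta\rceil$ and $s=2^l\sqrt\Delta$, for an integer $l\in(L,2L]$ to be chosen. If $C_\theta$ is large enough, then $s\le1/(2L)$. Put $r_j=\max(s,|b_j|)$ and $a_j=\E r_j$. Since $r_j\le s+b_j^2/s$,
\begin{equation}\label{eq:a}
a_j\le s(1+2\Delta/s^2)\le s(1+1/L)\le1/L.
\end{equation}

The functions $r_j$ are $v$-invariant. The convolution of a $v$-invariant function with one that changes sign under $v$ is zero. Expanding therefore gives
\begin{align*}
\mu_1*\mu_2={}&\tfrac12\big[\bar\mu_1(1+r_1)\big]*\big[\bar\mu_2(1-r_2)\big]
+\tfrac12\big[\bar\mu_1(1-r_1)\big]*\big[\bar\mu_2(1+r_2)\big]\\
&+\big[\bar\mu_1(r_1+b_1)\big]*\big[\bar\mu_2(r_2+b_2)\big].
\end{align*}
All six factors are nonnegative. Choose one of the three terms with probability equal to its mass, and let $\mu_1',\mu_2'$ be its normalized factors. This gives item 1. The factors of the first two terms are $v$-invariant, and the third term has mass $a_1a_2\le4s^2\le4^{2L+1}\Delta$. This gives item 2.

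For item 3, a direct calculation shows $\E\mu_1'=\bar\mu_1(1+a_2b_1)$. As $\bar\mu_1$ is $v$-invariant, it follows that
\[
\E\KL(\mu_1'\|U)=\KL(\bar\mu_1\|U)+\E\KL(\mu_1'\|\bar\mu_1),
\]
and likewise for $\mu_2'$. So it suffices to prove $\sum_j\E\KL(\mu_j'\|\bar\mu_j)\le(1+\theta)\Delta$. With $\Ent(F)=\E[F\ln(F/\E F)]$, we have
\[
\E\KL(\mu_1'\|\bar\mu_1)=\frac{1-a_2}2\Ent(1+r_1)+\frac{1+a_2}2\Ent(1-r_1)+a_2\Ent(r_1+b_1).
\]
We use $\Ent(F)\le\E[F\ln(F/z)-F+z]$, which holds for every constant $z>0$. Taking $z=1\pm s$ gives
\[
\tfrac12\Ent(1+r_1)+\tfrac12\Ent(1-r_1)\le\E\big[\xi(r_1)-\xi(s)-\xi'(s)(r_1-s)\big]\le\E\big[\xi(b_1)1_{|b_1|>s}\big].
\]
Taking $z=s$ and averaging over each pair $\{y,y+v\}$ gives
\[
s\Ent(r_1+b_1)\le\E\big[s^2\xi(b_1/s)1_{|b_1|\le s}+s|b_1|\ln(2|b_1|/s)1_{|b_1|>s}\big].
\]
Let $\chi(x)=x^2$ for $0\le x\le1$, and $\chi(x)=\ln(2x)/x$ for $x>1$. Combining these bounds with~\eqref{eq:a}, and arguing in the same way for $\mu_2'$, we get
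\[
\E\KL(\mu_j'\|\bar\mu_j)\le(1+1/L)\,\E\big[\xi(b_j)+b_j^2\chi(|b_j|/s)\big]\qquad(j=1,2).
\]
For every $x\ge0$ we have $\sum_{l\in\mathbb{Z}}\chi(2^{-l}x)\le\frac43+6\ln2\le6$. So one of the $L$ choices of $l$ has $\sum_j\E[b_j^2\chi(|b_j|/s)]\le12\Delta/L$. For this choice the total is at most $(1+1/L)(1+12/L)\Delta\le(1+\theta)\Delta$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:gap}}

Let $\Delta=\Delta_v(\mu_1)+\Delta_v(\mu_2)$. For a distribution $\mu$, let $\mu^\circ$ be the induced distribution on pairs $\{y,y+v\}$. The chain rule gives
\[
\KL(\mu\|\beta)=\KL(\mu^\circ\|\beta^\circ)+\Psi(\mu),
\]
where $\Psi(\mu)\in[0,\ln(1/p)]$ is the average relative entropy inside a pair.

In each pair, consider the point to which $\beta$ gives conditional probability $p$. Call the pair \emph{bad} if the conditional probability of this point under $\mu_3$ lies outside $[p/2,3/4]$. Let $b$ be the $\mu_3$-probability of the bad pairs. Then $\Psi(\mu_3)\ge c_pb$, for a constant $c_p>0$ that depends only on $p$. Set
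\[
\rho=\min\Big(p,\frac{c_p}4\Big),\qquad\theta=\frac\rho8,\qquad\tau=\min\Big(1,\frac{\rho}{8C_\theta\ln(1/p)}\Big),\qquad\Delta_0=\min\Big(\frac1{C_\theta},\frac{\tau c_p}2\Big).
\]

From each pair that is not bad, take a fraction $\rho$ of its $\mu_3$-mass, equally from its two points. This is possible because each point has conditional probability at least $p/2$. It writes $\mu_3$ as a mixture of a $v$-invariant component, of weight $\rho(1-b)$, and a remainder. Let $\mu_3''$ be a component chosen according to these weights.

Passing from $\mu_3$ to $\mu_3''$ increases the expectation of $\KL(\mu^\circ\|\beta^\circ)$ by the mutual information, in nats, between the component and the pair. Given a pair, the invariant component is chosen with probability $\rho$ if the pair is not bad, and with probability zero otherwise. Comparing with a $\rho$-biased coin bounds the mutual information by
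\[
b\ln\frac1{1-\rho}\le2\rho b\le\tfrac12\Psi(\mu_3).
\]

If $\mu_3''$ is the invariant component, let $(\mu_1',\mu_2')=(\bar\mu_1,\bar\mu_2)$. This does not change the convolution with $\mu_3''$, and it lowers the cost by $\Delta$. Otherwise, draw $(\mu_1',\mu_2')$ from Lemma~\ref{lem:split}. Finally, if $\mu_1'$ is $v$-invariant, let $\mu_3'$ have the same distribution on pairs as $\mu_3''$, and the conditional probabilities of $\beta$ inside each pair. This again preserves the convolution, and it makes $\Psi(\mu_3')=0$. In the remaining case, which has probability at most $C_\theta\Delta$, let $\mu_3'=\mu_3''$.

The expected convolution is $\mu_1*\mu_2*\mu_3$. The expected change in cost is at most
\[
-\rho(1-b)\Delta+\theta\Delta+\tau\Big(-\tfrac12\Psi(\mu_3)+C_\theta\Delta\ln(1/p)\Big)
\le-\tfrac34\rho\Delta+b\Big(\rho\Delta-\frac{\tau c_p}2\Big)<0. \eqno\qed
\]

\section{Sketching for Boolean and real-valued functions}\label{sec:consequences}

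\begin{proof}[Proof of Theorem~\ref{thm:f2}]
We may assume $\eps\le1/2$. Let $u(x,o)=1$ if $o=f(x)$ or $f(x)$ is undefined, and $u(x,o)=0$ otherwise. The streaming algorithm gives protocols of value $2/3$ on weight $(3/2+\eps)n$, with any number of players. Theorem~\ref{thm:main} with $\delta=1/15$ gives a sketch of value $3/5$. The majority of a constant number of independent copies has value $2/3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Round the output to a finite grid in $[0,1]$, fine enough that the squared error grows by at most $\delta/2$. Then apply Theorem~\ref{thm:main} with loss $\delta/2$ to the payoff $u(x,o)=1-|o-f(x)|^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Use the payoff from the proof of Theorem~\ref{thm:f2}, and fix a distribution $\cD$. Take the least $N$ allowed by Theorem~\ref{thm:mixing} for $d=c+1$ and $\eta=1/30$. Give $N$ players independent uniform inputs with sum $\z$, and give a last player $\x+\z$, where $\x\sim\cD$. The stream has length at most $(N+1)n$. Fix the randomness so that the average payoff is at least $2/3$.

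Transcripts of probability less than $2^{-N(c+1)}$ have total probability at most $2^{-N}\le\eta$. So some other transcript has conditional payoff at least $2/3-\eta$. Given that transcript, the $N$ inputs are independent with average deficiency at most $c+1$. Let $R$ be given by Theorem~\ref{thm:mixing}, and let $h$ be the last player's output function. The distribution of $h(x+\z+\bu_R)$ depends only on $x+R$, and its average payoff is at least $2/3-2\eta=3/5$. The minimax theorem and a majority vote complete the proof.
\end{proof}

\begin{remark}\label{rem:barrier}
\normalfont
Removing the polylogarithmic factor at linear length would give a linear-overhead result for a bounded number of players. Suppose that for some constants $A,B\ge1$, space $c$ on streams of length $An$ always gave a sketch of dimension $Bc$. Choose $0<\rho<1/2$ with binary entropy at most $1/(8B)$, and let $M=\lceil2A/\rho\rceil+1$. A streaming algorithm can simulate any $M$-player protocol by treating the sum of each block of $\lfloor\rho n\rfloor$ updates as one input. It stores the current block sum, the transcript and a counter. If the messages have $n/(8BM)$ bits, this takes space $n/(4B)+O(\log n)$. So for large $n$, every function with such a protocol would have a sketch of dimension $n/2$.

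This is a communication analogue of the polynomial Bogolyubov conjecture for sets of density $2^{-\Omega(n)}$. That conjecture is open, and the bounds of~\cite{San12,Fei26,HKL26,PRS26} are trivial at this density.
\end{remark}

\begin{thebibliography}{GGMT25}

\bibitem[AHLW16]{AHLW16}
Y.~Ai, W.~Hu, Y.~Li and D.~P. Woodruff.
New characterizations in turnstile streams with applications.
In \emph{CCC}, 2016.

\bibitem[Ar{\i}09]{Ari09}
E.~Ar{\i}kan.
Channel polarization: a method for constructing capacity-achieving codes for symmetric binary-input memoryless channels.
\emph{IEEE Trans. Inform. Theory}, 55(7), 2009.

\bibitem[CS10]{CS10}
E.~Croot and O.~Sisask.
A probabilistic technique for finding almost-periods of convolutions.
\emph{Geom. Funct. Anal.}, 20(6), 2010.

\bibitem[CZ25]{CZ25}
A.~Cohen and D.~Zakharov.
Moderate-doubling sets in $\ftwo^n$ intersect subspaces.
arXiv:2512.19884, 2025.

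\bibitem[Fei26]{Fei26}
Y.~Fei.
Improved almost-periodicity bounds and the Bogolyubov--Ruzsa lemma.
arXiv:2611.38354, 2026.

\bibitem[GGMT25]{GGMT25}
W.~T. Gowers, B.~Green, F.~Manners and T.~Tao.
On a conjecture of Marton.
\emph{Ann. of Math.}, 201(2), 2025. arXiv:2311.05762.

\bibitem[HKL26]{HKL26}
K.~Hosseini, Z.~Kelley and S.~Lovett.
Improvements and barriers on the Bogolyubov--Ruzsa theorem.
arXiv:2612.03344, 2026.

\bibitem[HLY19]{HLY19}
K.~Hosseini, S.~Lovett and G.~Yaroslavtsev.
Optimality of linear sketching under modular updates.
In \emph{CCC}, 2019. arXiv:1809.09063.

\bibitem[JLY26]{JLY26}
C.~Jiang, Y.~Liu and H.~Yu.
Turnstile streaming algorithms might (still) as well be linear sketches, for polynomial-length streams.
Preprint, 2026.

\bibitem[Kar98]{Kar98}
D.~R. Karger.
Random sampling and greedy sparsification for matroid optimization problems.
\emph{Math. Program.}, 82, 1998.

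\bibitem[KMSY18]{KMSY18}
S.~Kannan, E.~Mossel, S.~Sanyal and G.~Yaroslavtsev.
Linear sketching over $\ftwo$.
In \emph{CCC}, 2018.

\bibitem[KP20]{KP20}
J.~Kallaugher and E.~Price.
Separations and equivalences between turnstile streaming and linear sketching.
In \emph{STOC}, 2020.

\bibitem[LNW14]{LNW14}
Y.~Li, H.~L. Nguyen and D.~P. Woodruff.
Turnstile streaming algorithms might as well be linear sketches.
In \emph{STOC}, 2014.

\bibitem[LW86]{LW86}
N.~Littlestone and M.~K. Warmuth.
Relating data compression and learnability.
Manuscript, 1986.

\bibitem[PRS26]{PRS26}
J.~Polcyn, C.~Reiher and T.~Schoen.
The last Schoen theorem.
arXiv:2612.02101, 2026.

\bibitem[San12]{San12}
T.~Sanders.
On the Bogolyubov--Ruzsa lemma.
\emph{Anal. PDE}, 5(3), 2012.

\bibitem[TV06]{TV06}
T.~Tao and V.~Vu.
\emph{Additive Combinatorics}.
Cambridge University Press, 2006.

\end{thebibliography}

\end{document}
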